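\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\newtheorem{Res}{Theorem}
\newtheorem{CorRes}{Corollary}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem*{Question}{Question}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Sc}{Sc}
\DeclareMathOperator{\Sec}{Sec}
\title{The sharp quantitative Cartan--Hadamard inequality and isoperimetric comparison involving the scalar curvature without lower curvature bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\noindent{\sc abstract}. We prove the sharp quantitative isoperimetric inequality in every Cartan--Hadamard manifold, with a constant that depends only on the dimension. The isoperimetric deficit of a set controls the square of its asymmetry, the oscillation of its normal, and the curvature it contains. We deduce that the scalar curvature determines the second term of the isoperimetric profile at small volumes in every complete manifold with sectional curvature bounded above and positive injectivity radius. No curvature is assumed to be bounded below. Finally, in Cartan--Hadamard manifolds with uniformly negative scalar curvature we improve the Euclidean inequality at all volumes, with growth $v/\log v$ for large $v$.

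\medskip
\noindent{\it Key Words:} Cartan--Hadamard manifolds, quantitative isoperimetric inequality, scalar curvature, small volumes, finite perimeter sets, Sobolev inequalities.

\medskip
\noindent{\bf AMS subject classification:} 49Q20, 53C20, 53C21, 53C23, 53C42.

\tableofcontents

\section{Introduction}

This section is informal; definitions and exact statements are in Section \ref{S2}. The isoperimetric profile $I_M(v)$ of a Riemannian manifold $M^n$ is the infimum of the perimeters of its subsets of volume $v$. In $\R^n$ it equals $c_nv^{(n-1)/n}$. The Aubin--Cartan--Hadamard conjecture \cite{Aub76} predicts that this is a lower bound in every Cartan--Hadamard manifold, that is, in every complete simply connected manifold with $\Sec\le0$. The cases $n=2,3,4$ are due to Weil \cite{Wei26}, Kleiner \cite{Kle92} and Croke \cite{Cro84}. In 2026 Chen, Ghomi and Wang \cite{CGW26} reached $n\le9$, and a preprint of OpenAI settled all dimensions. We shall use the following case of that result.

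\begin{Thm}[Theorem 1.1 of \cite{OAI26a}]\label{CH}
In a Cartan--Hadamard manifold of dimension $n\ge2$, every set of finite volume and finite perimeter satisfies $P(\Omega)\ge c_n|\Omega|^{(n-1)/n}$.
\end{Thm}

The equality case is treated in \cite{OAI26a,ADNR26b}, and CAT(0) spaces in \cite{OAI26b,Lyt26}. The conjecture had earlier been approached through small volumes \cite{MJ00,Dru02,NO16,ADNR26a}. There a finer phenomenon appears: only the scalar curvature matters. Druet \cite{Dru02} proved this for compact manifolds, and Nardulli and Osorio Acevedo for noncompact ones of bounded geometry.

\begin{Thm}[\cite{NO16}]\label{NO}
Let $M^n$ be complete, with $|\Sec|\le K$ and positive injectivity radius. If $\sup\Sc<n(n-1)k_0$, then for small volumes $I_M$ is at least the profile of the space form $\mathbb M^n_{k_0}$.
\end{Thm}

Theorem \ref{CH} needs only an upper curvature bound, but it does not measure the effect of curvature. Theorem \ref{NO} measures it, but needs a lower curvature bound, although negative curvature ought only to help.

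\begin{Question}
How much perimeter does negative curvature cost? Must an almost optimal set be almost a flat ball, at a rate independent of the manifold?
\end{Question}

In $\R^n$ the sharp rate is the theorem of Fusco, Maggi and Pratelli \cite{FMP08}; see also \cite{FiMP10,CL12} and the stronger form of Fusco and Julin \cite{FJ14}. It is known in hyperbolic space \cite{BDS15}. On closed manifolds it fails in general, and holds generically with constants depending on the metric \cite{CES23}. Our Theorem \ref{T1} gives the sharp rate in all Cartan--Hadamard manifolds at once, together with a curvature remainder. Theorem \ref{T2} removes the lower curvature bound from Theorem \ref{NO}. Theorem \ref{T3} shows that scalar curvature improves Theorem \ref{CH} at every volume.

The difficulty is that Cartan--Hadamard manifolds have no compactness. A unit ball may have arbitrarily large volume, and there is no uniform regularity theory for isoperimetric boundaries. So we can neither pass to limit manifolds nor write boundaries as small graphs.

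The proof of Theorem \ref{T1} starts with the selection principle of Cicalese and Leonardi \cite{CL12}, applied to a functional modelled on that of \cite{FJ14}. A sharp Sobolev inequality on the boundary of the selected set shows that the set lies between two close concentric balls. Inequalities of this kind, obtained from radial variations and a lower dimensional filling inequality, are the basis of \cite{OAI26a,OAI26b,Lyt26}. We claim no novelty for Proposition \ref{Sob}; we prove it because we need it on singular boundaries, along with its error terms. Its proof uses Hersch's balancing \cite{Her70} in the manner of \cite{FL12}. Two new steps follow. First, a calibration replaces Fuglede's expansion \cite{Fug89}. It requires no regularity and retains the curvature term with its sharp coefficient. Second, we linearize the metric in distance coordinates (compare \cite{Per94}), where it is controlled only in $W^{1,1}$. The quadratic terms that cannot be estimated turn out to have a favourable sign.

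\section{Main results}\label{S2}

Manifolds are smooth, connected, complete and of dimension $n\ge2$. We put $m=n-1$, write $\omega=\omega_n$ for the volume of the Euclidean unit ball $B$, and set
\[
c_n=n\omega^{1/n},\qquad \gamma_n=\frac1{2n(n+2)\omega^{2/n}}.
\]
Volume, perimeter, reduced boundary and outer unit normal are $|E|$, $P(E)$, $\partial^*E$ and $\nu$. Inclusions are understood up to null sets.

\begin{Def}
The \textbf{deficit} of a set of finite volume and perimeter is $D(E)=P(E)-c_n|E|^{m/n}$.
\end{Def}

Let $M$ be Cartan--Hadamard and $y\in M$. We write $r=d(y,\cdot)$, $F_y=r^2/2$ and $\log_y=\exp_y^{-1}$. We put $E_y=\log_y(E)\subset T_yM\cong\R^n$, and denote Lebesgue measure on $T_yM$ by $d\xi$ or $|\cdot|_0$. Let $J$ be the Jacobian of $\exp_y$, so that $dv=J\,d\xi$. By Rauch's theorem,
\begin{equation}\label{comp}
\log_y\text{ is $1$-Lipschitz},\quad \Hess F_y\ge g,\quad J\ge1,\quad \Delta r-\frac mr=\frac{\partial_rJ}J\ge0 .
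\end{equation}
The class of Cartan--Hadamard manifolds is invariant under scaling, so we may normalize the volume.

\begin{Res}[Sharp quantitative Cartan--Hadamard inequality]\label{T1}
There is $C=C(n)$ with the following property. Let $\Omega$ be a set of finite perimeter with $|\Omega|=\omega$ in a Cartan--Hadamard manifold $M^n$. Then there is $y\in M$ such that
\begin{multline*}
|\Omega_y\triangle B|_0^2+\int_{\partial^*\Omega}\Big(|\nu-\nabla r|^2+\frac{(r-1)^2}{1+r^2}\Big)\\
+\big(|\Omega|-|\Omega_y|_0\big)+\int_\Omega\frac r{1+r^2}\Big(\Delta r-\frac mr\Big)\le C\,D(\Omega).
\end{multline*}
\end{Res}

\begin{Rem}
All the terms on the left are nonnegative. The first line measures the shape of $\Omega$ and the second measures curvature. The exponent $2$ is optimal already in $\R^n$. The linear dependence on the curvature terms is optimal too, as balls in constant curvature $-\eps$ show. If $D(\Omega)=0$, then $\Omega_y=B$ and $J=1$ on $B$, so $\Omega$ is a flat ball.
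\end{Rem}

\begin{Res}[Sharp small volumes without lower curvature bounds]\label{T2}
Given $K,i_0,\eps>0$ and $S\in\R$, there is $v_0=v_0(n,K,i_0,S,\eps)>0$ with the following property. If $M^n$ satisfies
\[
\Sec\le K,\qquad \operatorname{inj}_M\ge i_0,\qquad \Sc\le S,
\]
then every set of finite perimeter with $|\Omega|\le v_0$ satisfies
\[
P(\Omega)\ge c_n|\Omega|^{m/n}\big(1-\gamma_n(S+\eps)|\Omega|^{2/n}\big).
\]
\end{Res}

\begin{CorRes}[Comparison and asymptotic expansion]\label{C1}
Suppose that $\Sec\le K$ and $\operatorname{inj}_M\ge i_0>0$, and let $S_g=\sup\Sc$. Then
\[
I_M(v)=c_nv^{m/n}\big(1-\gamma_nS_gv^{2/n}+o(v^{2/n})\big)\qquad\text{as }v\to0^+.
\]
If $S_g<n(n-1)k_0$, then $I_M(v)>I_{\mathbb M^n_{k_0}}(v)$ for $0<v\le v_1(n,K,i_0,S_g,k_0)$.
\end{CorRes}

\begin{Res}[Scalar curvature at all volumes]\label{T3}
There is $c=c(n)>0$ such that, in a Cartan--Hadamard manifold $M^n$ with $\Sc\le-s<0$,
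\[
I_M(v)\ge c_nv^{m/n}\Big(1+\frac{c\,x}{(1+\sqrt x)\log(2+x)}\Big),\qquad x=sv^{2/n},\quad v>0.
\]
\end{Res}

\begin{Rem}
Our constants are not explicit. We do not prove the analogue of Theorem \ref{T1} with a hyperbolic model, and we do not know whether the logarithm in Theorem \ref{T3} can be removed.
\end{Rem}

In Sections \ref{S3}--\ref{S5} all manifolds are Cartan--Hadamard. In statements about sequences the manifold may vary with the index $k$, which we often omit.

\section{Sobolev inequalities on almost minimizing boundaries}\label{S3}

\begin{Def}
A bounded set $E$ of finite perimeter and positive volume is \textbf{$\Lambda$-minimal} if there is $t>0$ such that $P(E)\le P(E')+\Lambda|E\triangle E'|$ whenever $|E\triangle E'|\le t$.
\end{Def}

We use the standard regularity theory for such sets (\cite[Part III]{Mag12}, \cite{Mor03}). After a null modification, $\Sigma=\partial E$ is compact. It is a $C^1$ hypersurface outside a closed $\mathcal H^m$-null set, which is empty if $n\le7$. In this section integrals are over $\Sigma$, and $\nabla u$ is the tangential gradient. Comparing $E$ with its images under the flow of a smooth vector field $Y$ gives
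\begin{equation}\label{fv}
\int\dv_\Sigma Y=\int H\langle Y,\nu\rangle,\qquad |H|\le\Lambda .
\end{equation}
Since $\Hess F_p\ge g$, the monotonicity formula holds as in $\R^n$. Hence
\begin{equation}\label{dens}
\mathcal H^m(\Sigma\cap B(p,t))\ge\omega_me^{-\Lambda t}t^m\qquad(p\in\Sigma,\ t>0).
\end{equation}

For $y\in M$ and $a>0$ put
\[
\varrho=\frac{2a}{a^2+r^2},\qquad X=\frac{2\,\mathrm{grad}\,F_y}{a^2+r^2},\qquad
\Phi=(\Phi_0,\dots,\Phi_n)=\frac{(a^2-r^2,\ 2a\log_y)}{a^2+r^2}.
\]
The map $\Phi$ is $\log_y$ followed by an inverse stereographic projection with conformal factor $\varrho$. Therefore
\begin{equation}\label{Phi}
|\Phi|=1,\qquad |\nabla\Phi|^2\le m\varrho^2\quad\text{on }\Sigma.
\end{equation}
Let $X^\top$ be the tangential part of $X$, let $X^\perp=\langle X,\nu\rangle$, and let $\tau=\tr_\Sigma\Hess F_y-m\ge0$.

\begin{Lem}\label{Hardy}
For every smooth $u$,
\begin{multline*}
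\int u^2\Big[\varrho^2+\Big(X^\perp-\frac Hm\Big)^2+\frac{m-2}m|X^\top|^2+\frac{4\tau}{m(a^2+r^2)}\Big]\\
+\frac4m\int u\langle\nabla u,X^\top\rangle=\int\frac{H^2}{m^2}u^2 .
\end{multline*}
\end{Lem}
\begin{proof}
We have $\dv_\Sigma X=2(m+\tau)/(a^2+r^2)-|X^\top|^2$ and $4/(a^2+r^2)=\varrho^2+|X|^2$. Apply \eqref{fv} to $u^2X$, multiply by $2/m$, and complete the square in $X^\perp$.
\end{proof}

\begin{Lem}\label{bal}
Let $\mu$ be a compactly supported probability measure without atoms. Then $\int\Phi\,d\mu=0$ for some $y$ and $a$.
\end{Lem}
\begin{proof}
The critical point equations of $\Psi(y,a)=\int\log(a+r^2/a)\,d\mu$ are $\int\Phi\,d\mu=0$. Since $a+r^2/a\ge\max(a,2r)$, the function $\Psi$ tends to $+\infty$ as $a\to\infty$ or $y\to\infty$. Choose $t$ so that every ball of radius $t$ has measure at most $1/3$. For small $a$ we have $\Psi\ge\frac13\log a+\frac23\log(t^2/a)$, which tends to $+\infty$ as $a\to0$. So $\Psi$ has a minimum.
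\end{proof}

\begin{Prop}\label{Sob}
Let $m\ge3$, $q=\frac{2m}{m-2}$ and $b=\frac4{m(m-2)}$. If $E$ is $\Lambda$-minimal, then every smooth $u$ satisfies
\[
\int\Big(b|\nabla u|^2+\frac{\Lambda^2}{m^2}u^2\Big)\ge(n\omega)^{2/m}\|u\|_{L^q(\Sigma)}^2 .
\]
\end{Prop}
\begin{proof}
\emph{Step 1.} We claim that for each $\eps>0$ there is $C_\eps$, depending on $M$ and $E$, such that
\begin{equation}\label{almost}
(1-\eps)(n\omega)^{2/m}\|u\|_q^2\le b\int|\nabla u|^2+C_\eps\int u^2 .
\end{equation}
Work in normal coordinates on a ball of small radius $t$, where the metric is Euclidean up to a factor $1+o(1)$ as $t\to0$. Let $u$ be supported in this ball. For almost every $c>0$, the restriction $T$ of $\partial[E]$ to $\{|u|>c\}$ is an integral current. Almgren's theorem \cite{Alm86} gives an integral current $T'$ in the ball with $\partial T'=\partial T$ and
\[
\mathbf M(T')\le(1+o(1))\big(\mathbf M(\partial T)/c_m\big)^{m/(m-1)}.
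\]
By coning, $T-T'=\partial Q$ with $\mathbf M(Q)\le Ct\,\mathbf M(T-T')$. Let $E'$ be the set where $[E]-Q$ has positive multiplicity. Then $P(E')\le P(E)-\mathbf M(T)+\mathbf M(T')$ and $|E\triangle E'|\le\mathbf M(Q)$. So $\Lambda$-minimality gives $\mathbf M(T)\le(1+o(1))\mathbf M(T')$.

Thus the superlevel sets of $|u|$ in $\Sigma$ satisfy the isoperimetric inequality of $\R^m$ up to a factor $1+o(1)$. Schwarz symmetrization and the sharp Sobolev inequality of $\R^m$ \cite{Aub76,Tal76} give \eqref{almost} for such $u$, with $C_\eps=0$. A partition of unity proves the claim.

\emph{Step 2.} Fix $h>\Lambda/m$. Let $Y$ be the infimum of $\int(b|\nabla u|^2+h^2u^2)$ under the constraint $\|u\|_q=1$, on the closure $W^{1,2}(\Sigma)$ of the smooth functions. Suppose that $Y<(n\omega)^{2/m}$. The embedding of $W^{1,2}(\Sigma)$ in $L^2$ is compact, by Rellich's theorem on the regular part and \eqref{almost}. Then \eqref{almost} and the Brezis--Lieb lemma \cite{BL83} show, as in the Yamabe problem, that $Y$ is attained by some $u$.

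Let $\phi$ be smooth with $\int|u|^q\phi=0$. Expand the minimality of $u$ along $u(1+t\phi)$ to second order, and use the Euler--Lagrange equation tested with $u\phi$ and $u\phi^2$. This gives
\[
b\int u^2|\nabla\phi|^2\ge(q-2)Y\int|u|^q\phi^2,\qquad\text{where } q-2=mb .
\]
Apply Lemma \ref{bal} to $|u|^qd\mathcal H^m$ and sum over $\phi=\Phi_i$. By \eqref{Phi} we get $Y\le\int u^2\varrho^2$. On the other hand, Lemma \ref{Hardy} extends to $u$ by density, and
\[
\frac{m-2}mu^2|X^\top|^2+\frac4mu\langle\nabla u,X^\top\rangle\ge-b|\nabla u|^2 .
\]
Hence $\int u^2\varrho^2\le\int(b|\nabla u|^2+\Lambda^2u^2/m^2)<Y$, a contradiction. Finally let $h\to\Lambda/m$.
\end{proof}

\section{Almost optimal sets are close to balls, and the proof of Theorem \ref{T1}}\label{S4}

The barycenter of a bounded set $E$ is the minimum point $y$ of $\int_Ed(y,\cdot)^2$. It satisfies $\int_E\log_y\,dv=0$. The barycenter of a boundary is defined in the same way.

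\begin{Prop}\label{pinch}
Let $E_k\subset M_k$ be $\Lambda_k$-minimal, with $\Lambda_k\to m$, $P(E_k)\to n\omega$ and $|E_k|\to\omega$. Let $y_k$ be the barycenter of $E_k$. Then there are $\eta_k\to0$ such that
\[
B(y_k,1-\eta_k)\subset E_k\subset B(y_k,1+\eta_k).
\]
\end{Prop}
\begin{proof}
We first find a point $y$ such that $r\to1$ in measure on $\Sigma$. Averages are taken over $\Sigma$.

\emph{Case $m\ge3$.} Choose $y$ and $a$ with $\fint\Phi=0$. Apply Proposition \ref{Sob} to $1+t\Phi_i$, and let $k\to\infty$ and then $t\to0$. Since $|\Phi_i|\le1$, the expansion in $t$ is uniform, and we obtain
\begin{equation}\label{poin}
\fint|\nabla\Phi_i|^2\ge m\fint\Phi_i^2-o(1).
\end{equation}
Summing and using \eqref{Phi} gives $\fint\varrho^2\ge1-o(1)$. Lemma \ref{Hardy} with $u=1$ now shows that
\[
|H|/m\to1,\qquad X^\perp-H/m\to0,\qquad X^\top\to0\qquad\text{in }L^2.
\]
So $|X|\to1$ in measure. Since $|\nabla\Phi_0|\le2|X^\top|$, \eqref{poin} gives $\fint\Phi_0^2\to0$, that is, $r/a\to1$ in measure. Then $a|X|=2ar/(a^2+r^2)\to1$ in measure, and hence $a\to1$.

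\emph{Case $m=2$.} Use Lemma \ref{Hardy} with $u=1$ and center $p\in\Sigma$, and let $a\to0$. Since $\liminf\int\varrho^2\ge4\pi$, we get Simon's inequality \cite{Sim93} with remainder:
\[
\int\Big(\frac{2\langle\nabla r,\nu\rangle}r-\frac H2\Big)^2+\int\frac{2\tau}{r^2}\le\int\frac{H^2}4-4\pi\le o(1),
\]
uniformly in $p$. In particular $|H|/2\to1$ in $L^2$, and $r\le2+o(1)$ outside a set of measure $o(1)$. By \eqref{dens}, $\operatorname{diam}\Sigma\le3$ for large $k$. So $\int\tau\to0$, and \eqref{fv} gives
\[
2+o(1)=\fint(2+\tau)=\fint Hr\langle\nabla r,\nu\rangle=\fint d(p,\cdot)^2+o(1).
\]
Now let $y$ be the barycenter of $\Sigma$ and $r=d(y,\cdot)$. As $\log_y$ is $1$-Lipschitz and has mean zero, $2\fint r^2\le\fint\!\fint d^2=2+o(1)$. Also $m\le\Lambda\fint r$, by \eqref{fv} applied to the gradient of $F_y$. Hence $\fint(r-1)^2\to0$.

\emph{Case $m=1$.} Consider a component of $\Sigma$, of length $\ell$ and with barycenter $y$. On it, \eqref{fv} and Wirtinger's inequality for $\log_y$ give
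\[
1/\Lambda\le\fint r\le\Big(\fint r^2\Big)^{1/2}\le\ell/2\pi .
\]
So for large $k$ there is only one component, and $\fint(r-1)^2\to0$.

In all cases \eqref{dens} now yields $\Sigma\subset\{|r-1|<\eta\}$ with $\eta\to0$. Since $E$ is bounded, $E\subset B(y,1+\eta)$. If $E$ were disjoint from $B(y,1-\eta)$, the divergence theorem for $(r-1+\eta)\nabla r$ would give $|E|\le2\eta P(E)$, which is false for large $k$. So $B(y,1-\eta)\subset E$.

Finally, let $y'$ be the barycenter of $E$. By strong convexity of $\int_Ed(\cdot,x)^2dv(x)$,
\[
|E|\,d(y,y')\le\Big|\int_E\log_y\,dv\Big|\le2\big(|E|-\omega(1-\eta)^n\big)\to0 .
\]
So we may replace $y$ by $y'$.
\end{proof}

We now introduce the functional that carries all the terms of Theorem \ref{T1}. Let
\[
\varphi(r)=\frac{2r}{1+r^2},\qquad \kappa(r)=\varphi'+\frac{m\varphi}r=\frac{2(n+(n-2)r^2)}{(1+r^2)^2}.
\]
Then $0<\kappa\le2n$, $\kappa'<0$ for $r>0$, $\kappa(1)=m$ and $\int_B\kappa\,d\xi=n\omega$. Define
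\[
\Gamma_y(E)=\int_{E_y}\kappa\,d\xi,\qquad \Gamma=\sup_y\Gamma_y,\qquad \E(E)=P(E)-\Gamma(E).
\]
Since $J\ge1$, we have $|\Gamma(E)-\Gamma(E')|\le2n|E\triangle E'|$. Moreover
\begin{equation}\label{Gam}
\Gamma_y(E)=n\omega+m(|E_y|_0-\omega)-\int_{E_y\triangle B}|\kappa-m|\,d\xi .
\end{equation}
For $0<R<1$ we also put
\[
G_y(R)=\int_{B(y,R)}\Big[\Delta r-\frac mr+m\Big(1-\frac1J\Big)\Big(\frac1r-1\Big)\Big]dv .
\]
Its integrand is nonnegative.

\begin{Prop}\label{local}
There are $\eta_0,C>0$, depending only on $n$, with the following property. Let $0<\eta\le\eta_0$. Let $E$ have finite perimeter, barycenter $y$ and volume $\omega+\delta$, with $|\delta|\le\eta$. Suppose that $B(y,1-\eta)\subset E\subset B(y,1+\eta)$. Then
\[
\E(E)\le C\big(D(E)+\delta^2\big),\qquad D(E)+C\delta^2\ge(1-C\eta)\,G_y(1-\eta).
\]
\end{Prop}
\begin{proof}
Write $\nu_r=\langle\nu,\nabla r\rangle$ and consider the nonnegative quantities
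\begin{gather*}
T=\int_{\partial^*E}(1-\nu_r)=P(E)-\int_E\Delta r,\qquad
\Theta=|E|-|E_y|_0=\int_E\Big(1-\frac1J\Big)dv,\\
Z=\int_{E_y\triangle B}\Big|\frac1r-1\Big|d\xi,\qquad
G=\int_E\Big(\Delta r-\frac mr\Big)dv+m\int_{E\cap B(y,1)}\Big(1-\frac1J\Big)\Big(\frac1r-1\Big)dv.
\end{gather*}
Note that $G\ge G_y(1-\eta)$, $\Theta\le C\eta$ and $Z\le C\eta^2$. On the unit sphere $\mathbb S\subset T_yM$ define
\[
w(\theta)=\int_0^\infty(\chi_{E_y}-\chi_B)(r\theta)\,r^{n-2}dr,\qquad\text{so that }|w|\le C\eta .
\]
We have
\begin{equation}\label{mean}
\int_{\mathbb S}w=\int(\chi_{E_y}-\chi_B)\frac{d\xi}r=\delta-\Theta-Z .
\end{equation}
Since $m\int_Bd\xi/r=n\omega$, it follows that
\[
P(E)=n\omega+m\delta+T+\int_E\Big[\Delta r-\frac mr+m\Big(1-\frac1J\Big)\Big(\frac1r-1\Big)\Big]dv-mZ .
\]
By concavity $c_n|E|^{m/n}\le n\omega+m\delta$. Therefore
\begin{equation}\label{main}
D(E)\ge T+G-m\eta\Theta-mZ .
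\end{equation}

\emph{Step 1: $\Theta\le C(T+G)$.} Let $\psi=\min(r^{-n},2^n)$ and $Y=-\psi(1-1/J)\nabla r$. Then
\[
\dv Y=-\Big(1-\frac1J\Big)\Big(\psi'+\frac{m\psi}r\Big)-\psi\Big(\Delta r-\frac mr\Big).
\]
The factor $-(\psi'+m\psi/r)$ equals $r^{-n-1}$ for $r>1/2$ and $-2^nm/r$ for $r<1/2$. The flux of $Y$ out of $E$ is at most $2^n\int(\nu_r)_-\le2^nT$. Also $\int_{B(y,1/2)}(1-1/J)r^{-1}dv\le CG$. The divergence theorem gives the claim.

\emph{Step 2: a bound for $Z$.} For almost every $\theta$, the section of $E_y$ along the ray through $\theta$ is a finite union of intervals. Let $N(\theta)+1$ be their number. By slicing,
\[
\int_{\mathbb S}N=\int_{\partial^*E}\frac{(\nu_r)_-}{Jr^m}\le CT .
\]
A ray with $N=0$ contributes at most $(\frac12+C\eta)w(\theta)^2$ to $Z$, and any ray contributes at most $C\eta^2$. Thus
\[
Z\le\big(\tfrac12+C\eta\big)\|w\|_2^2+C\eta^2T .
\]
Since $y$ is the barycenter, $|\int_{E_y}\xi\,d\xi|\le2\Theta$, and so $|\int_{\mathbb S}w\theta|\le C(\Theta+Z)$. Let $w^\perp$ be the part of $w$ orthogonal to the spherical harmonics of degrees $0$ and $1$. With \eqref{mean} we get $\|w\|_2^2\le\|w^\perp\|_2^2+C(\delta^2+\Theta^2+Z^2)$. Absorbing the term $Z^2$,
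\begin{equation}\label{Z}
Z\le\big(\tfrac12+C\eta\big)\|w^\perp\|_2^2+C\eta(T+\Theta)+C\delta^2 .
\end{equation}

\emph{Step 3: the calibration.} Solve $\Delta_{\mathbb S}f=2nw^\perp$ and put $\beta=|\nabla_{\mathbb S}f|$. Elliptic estimates give $f\in C^1\cap W^{2,2}$ and $\beta\le C\eta$. The eigenvalues of degree at least two are at least $2n$, so
\[
\int_{\mathbb S}\beta^2\le2n\|w^\perp\|_2^2.
\]
Regard $\nabla_{\mathbb S}f(\xi/|\xi|)$ as a vector field on $T_yM$, and set
\[
Y=\frac1J\,d\exp_y(\nabla_{\mathbb S}f)+\sqrt{1-\beta^2}\;\nabla r .
\]
The two summands are orthogonal by Gauss's lemma. The singular values of $d\exp_y$ are at least $1$ and have product $J$, so each is at most $J$. Hence $|Y|\le1$. Moreover
\[
\dv Y=\frac{\Delta_{\mathbb S}f}{Jr}+\sqrt{1-\beta^2}\,\Delta r .
\]
Integrate over $E$, approximating $f$ by smooth functions. The first term gives $\int_{\mathbb S}w\Delta_{\mathbb S}f=2n\|w^\perp\|_2^2$. Therefore
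\[
T\ge2n\|w^\perp\|_2^2-\big(\tfrac12+C\eta^2\big)\int_E\beta^2\Delta r\,dv .
\]
Split $\Delta r=\frac m{Jr}+\frac mr(1-\frac1J)+(\Delta r-\frac mr)$. This shows that
\[
\int_E\beta^2\Delta r\,dv\le(1+\eta)^m\int_{\mathbb S}\beta^2+C\eta^2(G+\Theta),
\]
and hence
\begin{equation}\label{T}
T\ge(n-C\eta)\|w^\perp\|_2^2-C\eta^2(G+\Theta).
\end{equation}

\emph{Step 4.} By Step 1, \eqref{Z} and \eqref{T},
\[
Z\le\Big(\frac1{2n}+C\eta\Big)T+C\eta G+C\delta^2 .
\]
Since $m/2n<1/2$, for small $\eta$ inequality \eqref{main} becomes
\[
D(E)+C\delta^2\ge\tfrac12T+(1-C\eta)G .
\]
This proves the second assertion. It also bounds $T$, $G$, $\Theta$ and $Z$ by $C(D(E)+\delta^2)$. Finally, \eqref{Gam} and $P(E)\le D(E)+n\omega+m\delta$ give $\E(E)\le D(E)+m\Theta+CZ$.
\end{proof}

For $0\le\eps<1$ put $\mathcal G_\eps(E)=D(E)+(|E|-\omega)^2-\eps\,\E(E)$.

\begin{Lem}\label{sel}
Let $W_k\subset M_k$ be closed geodesic balls and let $\eps_k\to0$, $0\le\eps_k<1$. Then $\mathcal G_{\eps_k}$ has a minimizer $E_k$ among the subsets of $W_k$. If $\limsup\mathcal G_{\eps_k}(E_k)\le0$, the sets $E_k$ satisfy the hypotheses of Proposition \ref{pinch} for large $k$.
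\end{Lem}
\begin{proof}
We have $\mathcal G_\eps=(1-\eps)P+\eps\Gamma+\psi(|\cdot|)$, where $\psi(v)=(v-\omega)^2-c_nv^{m/n}$. So a minimizer exists by the direct method. Since $\E\le P$,
\[
(1-\eps)D(E)+(|E|-\omega)^2\le\mathcal G_\eps(E)+\eps c_n|E|^{m/n}.
\]
By Theorem \ref{CH}, $D\ge0$. Hence $|E_k|\to\omega$ and $P(E_k)\to n\omega$.

For any competitor $E'$, convexity of $W$ gives $P(E'\cap W)\le P(E')$, and clearly $|E\triangle(E'\cap W)|\le|E\triangle E'|$. Compare $E$ with $E'\cap W$. Since $\Gamma$ is $2n$-Lipschitz and $\psi'(\omega)=-m$, we find that $E_k$ is $\Lambda_k$-minimal with $\Lambda_k\to m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
We claim that there is $\eps=\eps(n)>0$ such that $\mathcal G_\eps\ge0$ on all bounded sets of all Cartan--Hadamard $n$-manifolds. Otherwise Lemma \ref{sel} gives $\eps_k\to0$ and sets $E_k$ with $\mathcal G_{\eps_k}(E_k)<0$ to which Proposition \ref{pinch} applies. Proposition \ref{local} then gives $\E(E_k)\le C(D(E_k)+(|E_k|-\omega)^2)$. This is a contradiction once $C\eps_k\le1$.

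Intersecting with large balls extends the claim to sets of finite volume. Thus $\E(\Omega)\le D(\Omega)/\eps$. The function $y\mapsto\Gamma_y(\Omega)$ is continuous and vanishes at infinity; let $y$ be a maximum point. By \eqref{Gam},
\[
\E(\Omega)=D(\Omega)+m(|\Omega|-|\Omega_y|_0)+\int_{\Omega_y\triangle B}|\kappa-m|\,d\xi .
\]
The last integral is at least $c(n)|\Omega_y\triangle B|_0^2$, because $|\kappa-m|\ge c\min(|r-1|,1)$ and $|\Omega_y\triangle B|_0\le2\omega$. Next, $J\ge1$ and the divergence theorem for $\varphi\nabla r$ give
\[
\E(\Omega)\ge P(\Omega)-\int_\Omega\kappa\,dv=\int_{\partial^*\Omega}(1-\varphi\nu_r)+\int_\Omega\varphi\Big(\Delta r-\frac mr\Big)dv .
\]
Finally, $1-\varphi\nu_r$ is at least $1-\varphi=(r-1)^2/(1+r^2)$, and at least $\frac12(1-\nu_r)=\frac14|\nu-\nabla r|^2$.
\end{proof}

\section{Scalar curvature and the area of geodesic spheres}\label{S5}

The quantity $G_y$ depends on the Ricci curvature in the radial direction only, whereas our hypothesis concerns the scalar curvature. For a fixed smooth metric, Taylor's formula relates the two. The next proposition does so uniformly.

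\begin{Prop}\label{lin}
Fix $R\in(0,1)$. Let $y_k\in M_k$ and $s_k\to0^+$, and suppose that $\Sc\le-s_k$ on $B(y_k,R)$. Then
\[
\liminf_{k\to\infty}\frac{G_{y_k}(R)}{s_k}\ge\frac{\omega R^{n+2}}{2(n+2)} .
\]
\end{Prop}
\begin{proof}
Let $j(t)=\fint_{\mathbb S}J(t\theta)\,d\theta-1$ and $q=(tj)'$. Then $j$ is nonnegative and nondecreasing, so $q\ge0$. Integration by parts gives
\begin{equation}\label{Gq}
\frac{G_y(R)}{n\omega}=j(R)R^m-m\int_0^Rjt^mdt=\int_0^Rq(t)\big(R^{m-1}-R^m+t^m\big)dt .
\end{equation}
We pass to a subsequence realizing the lower limit, and later to further subsequences. We may assume that $G_y(R)=O(s)$. Then $j(R)=O(s)$. Identify $M$ with $\R^n$ by normal coordinates $\xi$ at $y$. On the ball $B_R$ we have $\int_{B_R}(J-1)\,d\xi=O(s)$.

\emph{Step 1: distance functions.} Let $t\le R-|p|$. The geodesic ball $B(p,t)$ has volume at least $\omega t^n$, and by \eqref{comp} it lies in the Euclidean ball with the same center and radius. So its volume is $\omega t^n+O(s)$, and it fills that Euclidean ball up to Lebesgue measure $O(s)$. Hence, for large $k$, two such geodesic balls meet whenever the Euclidean ones overlap by a fixed amount. Subdividing segments, we conclude that $d$ converges to the Euclidean distance, locally uniformly in $B_R\times B_R$.

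Put $e_p=\Hess F_p-g\ge0$ and $\alpha_p=\tr e_p$. In polar coordinates at $p$ we have $\alpha_p=r\partial_rJ/J$. So the volume bound and the radial monotonicity of $J$ give
\begin{equation}\label{ep}
e_p=O(s)\quad\text{in }L^1_{loc}\big(\{|\xi-p|<R-|p|\}\big).
\end{equation}

Let $\gamma$ be a unit speed geodesic segment in a fixed compact subset of $B_R$, and extend it at both ends by a small fixed length. It is uniformly close to a Euclidean line with some unit direction $v$. The function $F_p(\gamma(t))-t^2/2$ is convex and uniformly close to an affine function. Its derivative is therefore close to the slope of that function on the original segment:
\begin{equation}\label{der}
\langle\nabla F_p,\dot\gamma\rangle=\langle\gamma-p,v\rangle+o(1).
\end{equation}
Taking for $\gamma$ a geodesic issuing from $p'$, we get
\begin{equation}\label{gram}
\langle\nabla F_p,\nabla F_{p'}\rangle=\langle\xi-p,\xi-p'\rangle+o(1),
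\end{equation}
locally uniformly in $B_R$.

\emph{Step 2: a chart.} Fix a small $\sigma>0$, let $\mathbf e_i$ be the standard basis of $\R^n$, and put
\[
x_i=(F_0-F_{\sigma\mathbf e_i})/\sigma+\sigma/2 .
\]
On $B_{R-3\sigma}$ we have $x=\xi+o(1)$ and, by \eqref{gram}, $\langle\nabla x_i,\nabla x_l\rangle=\delta_{il}+o(1)$. By \eqref{der}, $(x\circ\gamma)'=v+o(1)$ along geodesics, so $x$ is injective. Thus $x$ is a chart, and by degree theory its image contains $B_{R-4\sigma}$.

The Christoffel symbols of this chart are the components of $-\Hess x_i$. They are $O(s)$ in $L^1$ by \eqref{ep}. Apply Poincar\'e's inequality, and make a linear change of $x$ that tends to the identity. On the coordinate ball $U=\{|x|<R-5\sigma\}$ we obtain
\[
g=\mathrm{Id}+sh_k,\qquad h_k\text{ bounded in }W^{1,1},\qquad sh_k\to0\text{ uniformly}.
\]
We may assume that $h_k\to h$ in $L^1(U)$. Below we use repeatedly that the product of a term which is $O(s)$ in $L^1$ and a term which tends to zero uniformly is $o(s)$ in $L^1$. Operators applied to limit objects are Euclidean and distributional.

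\emph{Step 3: the linearized Ricci curvature.} Fix $p$, and work on a ball in $U$ on which $e_p=O(s)$ in $L^1$. Let $V=\nabla F_p$ and $z=x-p$. In coordinates, $V\to z$ uniformly by \eqref{gram}, and $\partial V-\mathrm{Id}=O(s)$ in $L^1$. So
\[
V=x-p_k+sW_k,\qquad p_k\to p,\qquad W_k\to W\text{ in }L^1 .
\]
From $2F_p=g(V,V)$ and $dF_p=g(V,\cdot)$ we get, in $L^1$,
\[
F_p=\tfrac12|x-p_k|^2+sf+o(s),\qquad f=\langle W,z\rangle+\tfrac12h(z,z),\qquad \nabla f=W+hz .
\]
With $\mathsf D=z\cdot\nabla$ this gives
\begin{equation}\label{eik}
\mathsf Df-f=\tfrac12h(z,z).
\end{equation}
Since $\alpha_p=\dv_gV-n$, the nonnegative measures $s^{-1}\alpha_p\,dv$ converge weakly to
\[
\hat\alpha=\dv W+\tfrac12\mathsf D\tr h=\Delta f-\langle\dv h,z\rangle+(\tfrac12\mathsf D-1)\tr h .
\]
Using $(\mathsf D+1)\Delta=\Delta(\mathsf D-1)$ and \eqref{eik}, we compute
\begin{align*}
(\mathsf D+1)\Delta f&=\tfrac12(\Delta h)(z,z)+2\langle\dv h,z\rangle+\tr h,\\
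(\mathsf D+1)\langle\dv h,z\rangle&=(\nabla\dv h)(z,z)+2\langle\dv h,z\rangle,\\
(\mathsf D+1)(\tfrac12\mathsf D-1)\tr h&=\tfrac12(\Hess\tr h)(z,z)-\tr h .
\end{align*}
Hence $(\mathsf D+1)\hat\alpha=\mathcal R(z,z)$, where
\[
\mathcal R=\tfrac12\Delta h-\nabla\dv h+\tfrac12\Hess\tr h
\]
does not depend on $p$.

On the other hand, Bochner's formula for $F_p$ reads $-\Ric(V,V)=\alpha_p+|e_p|^2+V\alpha_p$. Since $e_p\ge0$, we have $|e_p|^2\le\alpha_p^2$. This yields the \emph{linear} inequality
\[
-\Ric(V,V)\le\dv_g(\alpha_pV)-m\alpha_p .
\]
Test it with a smooth compactly supported $\psi\ge0$ and pass to the limit:
\begin{equation}\label{ric}
\limsup\frac1s\int-\Ric(V,V)\,\psi\,dv\le\big\langle(\mathsf D+1)\hat\alpha,\psi\big\rangle=\big\langle\mathcal R(z,z),\psi\big\rangle .
\end{equation}

\emph{Step 4: the linearized scalar curvature.} Fix $x_0\in U$. Choose points $p_l$ so that the vectors $x_0-p_l$ are a small common multiple of the vectors $\mathbf e_i$ and $\mathbf e_i\pm\mathbf e_{i'}$ $(i<i')$. By \eqref{ep}, Step 3 applies near $x_0$ to each $p_l$. The tensors $(x_0-p_l)\otimes(x_0-p_l)$ span the symmetric matrices, and their sum is a multiple of the identity. So near $x_0$ there are smooth functions $\beta_l>0$ with
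\[
\sum_l\beta_l\,(x-p_l)\otimes(x-p_l)=\mathrm{Id}.
\]
Because $-\Ric\ge0$, we have
\[
-\sum_l\beta_l\Ric(\nabla F_{p_l},\nabla F_{p_l})\ge-(1-o(1))\Sc\ge(1-o(1))s.
\]
Apply \eqref{ric} to $\beta_l\psi$ and sum over $l$. We conclude that
\begin{equation}\label{scal}
\tr\mathcal R=\dv(\nabla\tr h-\dv h)\ge1\qquad\text{in }U .
\end{equation}

\emph{Step 5: spherical means.} Take $p=0$, for which Step 3 applies on all of $U$. Let $h_N(t)$, $h_T(t)$ and $\bar f(t)$ be the means over $\{|x|=t\}$ of $h(\partial_r,\partial_r)$, of $\tr h-h(\partial_r,\partial_r)$ and of $f$. Put $b=\bar f/t$. Then \eqref{eik} says that $b'=h_N/2$.

For $\chi\in C_c^\infty(0,R-5\sigma)$ we have
\[
n\omega\int\chi jt^mdt=\int\chi(r)\,dv-\int\chi(|x-p_k|)\,dx=s\int\Big(\chi'\frac f{|x|}+\frac\chi2\tr h\Big)dx+o(s).
\]
So $j/s$ converges as a distribution to
\[
\hat\jmath=\tfrac12(h_N+h_T)-t^{-m}(t^mb)'=\tfrac12h_T-mb/t .
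\]
Hence $2(t\hat\jmath)'=(th_T)'-mh_N$. The mean of the radial component of $\nabla\tr h-\dv h$ is
\[
(h_N+h_T)'-\Big(h_N'+\frac{mh_N-h_T}t\Big)=\frac2t(t\hat\jmath)' .
\]
Testing \eqref{scal} with radial nonincreasing functions shows that this mean is at least $t/n$. Thus the distributional limit of $q/s$ is at least $t^2/2n$ on $(0,R-5\sigma)$. Insert this in \eqref{Gq}, using $q\ge0$, and let $\sigma\to0$.
\end{proof}

\begin{Prop}\label{sharp}
Let $s_k\to0^+$, and let $W_k\subset M_k$ be closed geodesic balls on which $\Sc\le-s_k$. If $\Omega_k\subset W_k$ and $|\Omega_k|\to\omega$, then
\[
\liminf_{k\to\infty}\frac{D(\Omega_k)}{s_k}\ge\frac\omega{2(n+2)} .
\]
\end{Prop}
\begin{proof}
Rescaling by factors that tend to $1$ does not affect the statement. So we may assume that $|\Omega_k|=\omega$, and also that $D(\Omega_k)=O(s_k)$. Lemma \ref{sel} with $\eps_k=0$ gives sets $E_k\subset W_k$ with $D(E_k)\le D(\Omega_k)$ that satisfy the hypotheses of Proposition \ref{pinch}. Rescale again so that $|E_k|=\omega$.

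Fix $R<1$. For large $k$ we have $B(y_k,R)\subset E_k\subset W_k$, and Proposition \ref{local} gives $D(E_k)\ge(1-o(1))G_{y_k}(R)$. Apply Proposition \ref{lin} and let $R\to1$.
\end{proof}

\section{Isoperimetric comparison without lower curvature bounds}\label{S6}

\begin{proof}[Proof of Theorem \ref{T2}]
Put $I(v)=c_nv^{m/n}(1-\gamma_n(S+\eps)v^{2/n})$. Suppose that there are manifolds $M_k$ as in the statement and sets $\Omega_k$ with $|\Omega_k|\to0$ and $P(\Omega_k)<I(|\Omega_k|)$. By truncation we may assume that $\Omega_k$ is bounded. Choose $\theta_k\in(\frac12,1)$ with $P(\Omega_k)\le\theta_kI(|\Omega_k|)$.

\emph{Step 1: a counterexample of small diameter.} Consider the subsets $E\subset\Omega_k$ of positive volume with $P(E)\le\theta_kI(|E|)$. Small subsets of a compact region satisfy the isoperimetric inequality with an almost Euclidean constant \cite{BM82}. So the volumes of these sets are bounded away from zero, and by compactness there is one, $E=E_k$, of least volume.

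Let $o$ be a density point of $E$ and $V(t)=|E\cap B(o,t)|$. For almost every $t$ with $0<V(t)<|E|$, the choice of $E$ gives
\[
P(E)+2V'\ge P(E\cap B(o,t))+P(E\setminus B(o,t))\ge\theta_k\big(I(V)+I(|E|-V)\big).
\]
For small $a+b$ we have $I(a)+I(b)-I(a+b)\ge c(n)\min(a,b)^{m/n}$. Hence $V'\ge c\min(V,|E|-V)^{m/n}$. Integrating, $E\subset B(o,C(n)|E|^{1/n})$.

Put $\lambda=(|E|/\omega)^{2/n}\to0$ and divide the metric by $\lambda$. Now $|E|=\omega$, the diameter of $E$ is bounded, $\Sec\le K\lambda$, $\Sc\le S\lambda$, $\operatorname{inj}\ge i_0/\sqrt\lambda$, and
\begin{equation}\label{bad}
D(E)\le-\frac{(S+\eps)\,\omega\lambda}{2(n+2)} .
\end{equation}

\emph{Step 2: a conformal change} (compare \cite{LS20}). Fix $\beta>\max(K,i_0^{-2})$ with $4nm\beta>S$. Let $o$ be any point at bounded distance from $E$, and $r=d(o,\cdot)$. On the ball $\{\beta\lambda r^2<1\}$ consider the complete metric
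\[
g_o=e^{2f}g,\qquad f=-\log(1-\beta\lambda r^2).
\]
On this ball Hessian comparison gives $\Hess(r^2/2)\ge g/2$, so $\Hess f\ge\beta\lambda g$. The formula for a conformal change then gives $e^{2f}\Sec_{g_o}\le K\lambda-2\beta\lambda<0$. Thus the ball with the metric $g_o$ is a Cartan--Hadamard manifold. At bounded distance from $o$ we have $\Delta f\ge(2n\beta-o(1))\lambda$, and so
\begin{equation}\label{sco}
\Sc_{g_o}\le e^{-2f}(\Sc_g-2m\Delta f)\le-(4nm\beta-S-o(1))\lambda .
\end{equation}
Expanding perimeter and volume, the deficit of $E$ in the metric $g_o$ is
\begin{equation}\label{Do}
D_o(E)=D(E)+m\beta\lambda\Big(\int_{\partial^*E}r^2-n\int_Er^2\Big)+O(\lambda^2).
\end{equation}

\emph{Step 3: choice of the center.} By \eqref{bad} and \eqref{Do}, $D_o(E)\to0$. Apply Theorem \ref{T1} to $E$ in the metric $g_o$, rescaled by a factor $1+o(1)$. Since $E$ has bounded diameter, we obtain a point $y$ at bounded distance from $E$ such that
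\[
\int_{\partial^*E}d(y,\cdot)^2\to n\omega,\qquad\int_Ed(y,\cdot)^2\to\int_B|\xi|^2d\xi=\frac{n\omega}{n+2}.
\]
These limits hold for $g$ as well, because $g_o=(1+O(\lambda))g$ on bounded sets. Now repeat Step 2 with $o=y$. Formula \eqref{Do} becomes
\[
D_y(E)=D(E)+\frac{2nm\beta\,\omega\lambda}{n+2}+o(\lambda).
\]
On the other hand, \eqref{sco} and Proposition \ref{sharp} give
\[
D_y(E)\ge\frac{(4nm\beta-S)\,\omega\lambda}{2(n+2)}-o(\lambda).
\]
The terms containing $\beta$ cancel, and we obtain a contradiction with \eqref{bad}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
By approximation it suffices to consider smooth bounded domains $\Omega$. Normalize first $|\Omega|=\omega$. By Proposition \ref{sharp} there are $s_0,c>0$, depending only on $n$, such that $D(\Omega)\ge c\min(s,s_0)$. This proves the theorem for $x$ in any bounded interval.

For large $x$ we normalize instead $s=1$. We combine Croke's use of Santal\'o's formula \cite{Cro84} with a Riccati estimate in the spirit of \cite{OS84}. For a unit vector $v$ put $\psi(v)=\min(-\Ric(v,v),1)$. Since $\psi(v)\ge\Ric(v,v)/\Sc$, the mean of $\psi$ on each unit sphere is at least $1/n$.

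Let $v$ be an inward unit vector on $\partial\Omega$. Let $\gamma$ be its geodesic, $\ell$ the first exit time, and $A(t)=t^mJ(tv)$. The function $u=A'/A$ is nonnegative and satisfies $u'+u^2\ge\psi(\dot\gamma)$. If $\ell\ge1$, let $b'+b^2=\psi(\dot\gamma)$ with $b(1)=0$. Then $0\le b\le1$ and $b\le u$ on $[1,\ell]$. Since $A(1)\ge1$,
\[
\log A(\ell)\ge\int_1^\ell b\ge\int_1^\ell b^2\ge\int_0^\ell\psi(\dot\gamma)-2 .
\]
So for every value of $\ell$ we have $1+A(\ell)\ge\exp\big(\int_0^\ell\psi(\dot\gamma)-2\big)$.

Let $d\mu=|\langle v,\nu\rangle|\,dv\,d\mathcal H^m$ be the measure on inward unit vectors. Its mass is $\omega_mP$, where $P=P(\Omega)$. At each boundary point the area formula gives $\int A(\ell)\,dv\le P$, so $\int A(\ell)\,d\mu\le P^2$. Santal\'o's formula gives $\int\!\int_0^\ell\psi\,dt\,d\mu\ge\omega|\Omega|$. By Jensen's inequality,
\[
\log\Big(1+\frac P{\omega_m}\Big)+2\ge\frac{\omega|\Omega|}{\omega_mP}.
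\]
Hence $P\ge c|\Omega|/\log(2+|\Omega|)$. As $x=|\Omega|^{2/n}$, this proves the theorem for large $x$.
\end{proof}

\section{Asymptotic expansion of the isoperimetric profile}

\begin{proof}[Proof of Corollary \ref{C1}]
The number $S_g$ is finite, since $S_g\le n(n-1)K$. The geodesic ball of small volume $v$ centered at a fixed point $p$ has perimeter
\[
c_nv^{m/n}\big(1-\gamma_n\Sc(p)v^{2/n}+O_p(v^{4/n})\big).
\]
Choosing $p$ with $\Sc(p)$ close to $S_g$ gives the upper bound in the expansion. Theorem \ref{T2} with $S=S_g$ gives the lower bound. The profile of $\mathbb M^n_{k_0}$ has the displayed expansion with $\Sc(p)=n(n-1)k_0$. So the comparison follows from Theorem \ref{T2} with $\eps=\frac12(n(n-1)k_0-S_g)$.
\end{proof}

\end{document}
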